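\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{Symmetry of solutions with two ends or with density two\\ to the Allen-Cahn equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Entire solutions of the Allen-Cahn equation
\begin{equation}\label{AC}
-\Delta u=u-u^3,\qquad |u|<1,
\end{equation}
behave in many respects like complete minimal hypersurfaces. The counterpart of the Bernstein problem is the conjecture of De Giorgi, see \cite{GG,AC,Savin,DKW11}. Its stable version in $\R^3$ has now been proved \cite{Stable3,CFFFS}, and a proof in the remaining dimensions is announced in \cite{OAI}. These results characterize the solution $H(t)=\tanh(t/\sqrt2)$, which plays the role of a plane. This paper is about the solutions that come next, those with the energy of two planes.

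In $\R^2$ these are the four-end solutions. Gui \cite{Gui} proved that they are even with respect to two orthogonal lines, and the description of their moduli space in \cite{KLP} starts from this symmetry. In $\R^3$ there are also analogues of the catenoid. Write $X=(x,z)\in\R^2\times\R$ and $r=|x|$. We say that $u$ is of \emph{catenoid type} if it depends only on $r$ and $|z|$, if $u_r<0$ for $r>0$ and $u_z>0$ for $z>0$, and if
\begin{equation}\label{asy}
\sup_z|u(x,z)-H(|z|-k\log r-b)|\to0\quad\text{as }r\to\infty
\end{equation}
for some $k>\sqrt2/2$ and $b\in\R$. Such solutions were constructed in two limiting regimes in \cite{DKW13,ADW}, and for every $k>\sqrt2$ by Gui, Liu and Wei \cite{GLW}. Axial symmetry is part of the definition of a two-end solution in \cite{GLW}. The authors expected it to be automatic, as in Schoen's characterization of the catenoid \cite{Schoen}, and this is stated as a conjecture in \cite{GWW}.

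Progress so far has assumed finite Morse index. Florit-Simon \cite{FS} showed that finite index solutions with quadratic energy growth have finitely many planar or catenoidal ends. Liu, Wang, Wei and Wu \cite{LWWW} removed the energy assumption (see also \cite{Hu}) and proved that solutions of index one have two ends and are axially symmetric. These works rest on the curvature estimates that come from stability outside a ball. We prove the conjecture with no assumption on the index, the energy, or the regularity of the ends.

\begin{theorem}\label{main}
Let $u$ solve \eqref{AC} in $\R^3$ and let $Z=\{u=0\}$. Suppose that $|z|/|x|\to0$ as $(x,z)\to\infty$ in $Z$, and that $u(x,\cdot)$ has at most two zeros when $|x|$ is large. Then, after a translation and a change of sign, either $u=H(z)$ or $u$ is of catenoid type.
\end{theorem}

The growth condition is sharp. The almost parallel four-end solutions of \cite{DKPW}, extended trivially to $\R^3$, vanish on two graphs of arbitrarily small slope.

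Theorem \ref{main} follows from a result that assumes nothing about the nodal set. Let $W(u)=\frac14(1-u^2)^2$, $e=\frac12|\nabla u|^2+W(u)$, $\sigma=\int_\R H'^2$, and
\[
\Theta(q,R)=\frac1{\sigma\pi R^2}\int_{B_R(q)}e,\qquad \Theta_\infty=\lim_{R\to\infty}\Theta(0,R).
\]

\begin{theorem}\label{main2}
Let $u$ solve \eqref{AC} in $\R^3$ with $\Theta_\infty\le2$. After a rigid motion and a change of sign, one of the following holds.
\begin{enumerate}
\item[(i)] $u=H(z)$.
\item[(ii)] $u$ is of catenoid type.
\item[(iii)] $u$ is of Scherk type: it is even in $x_1$ and in $z$, $u_{x_1}<0$ for $x_1>0$, and $u_z>0$ for $z>0$. Moreover there is a pair of planes $\cC=\{|z|=\alpha|x_1|\}$, $\alpha>0$, such that $\dist(X,\cC)\le C_\kappa(1+|x_1|+|z|)^\kappa$ on $Z$ for every $\kappa>0$.
\end{enumerate}
\end{theorem}

The case $\Theta_\infty=1$ is due to Wang \cite{Wang}. The corresponding question for minimal surfaces, raised by Meeks (see \cite{MW}), has just been answered by Bi \cite{Bi}: \emph{a connected, properly embedded minimal surface in $\R^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface.} That theorem does not pass to \eqref{AC} by a limit, since the necks of $u$ may be as small as the width of a layer, and since layers interact. We use it once, in case (iii); Theorem \ref{main} does not depend on it. We do not address uniqueness within the class (ii), or periodicity in $x_2$ in the class (iii).

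The main difficulty is that two sheets of $Z$ may a priori be joined by infinitely many necks of all sizes. For stationary varifolds near a double plane this difficulty is discussed in \cite{BMW}. We work throughout with the stress-energy tensor, which needs no description of the necks. In Section \ref{double} we linearize near a double plane. The height function is subharmonic, so a lemma of Delort \cite{Delort} on vortex sheets applies and shows that its Hopf differential is holomorphic in the limit. In Section \ref{unique} we prove that the blow-down is unique, with a rate, by means of a vector field adapted from Simon's work on cylindrical cones \cite{Simon}. If the blow-down is a double plane, all necks attract one another, and in Section \ref{cat} the balancing formula confines them to a compact set. Section \ref{scherk} treats two distinct planes, using a quantity that is almost conserved along their intersection. Both cases end with the moving plane method, as in \cite{Gui,GLW,LWWW}.

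\section{Preliminary results}

\subsection{Compactness and regularity}

Let $P=W(u)-\frac12|\nabla u|^2$ and $T=eI-\nabla u\otimes\nabla u$. Then $P\ge0$ \cite{Modica}, and $P>0$ unless $u$ is one dimensional \cite{CGS}. The tensor $T$ is nonnegative and divergence free, with $\tr T=2e+P$ and $T_{zz}=P+|\nabla'u|^2$, where $\nabla'=\nabla_x$. Put $d=\dist(\cdot,Z)$. The inequality $P\ge0$ says that $H^{-1}(u)$ is $1$-Lipschitz. With the usual barriers and Schauder estimates this gives, for every $\kappa>0$,
\begin{equation}\label{decay}
ce^{-\sqrt2d}\le1-|u|\le C_\kappa e^{-(\sqrt2-\kappa)d},\qquad |\nabla^nu|\le C_n\sqrt{W(u)}\quad(n\ge1).
\end{equation}
Likewise, a solution of $\Delta\varphi=W''(u)\varphi$ satisfies
\begin{equation}\label{jac}
|\varphi(X)|+|\nabla\varphi(X)|\le C_\kappa e^{-(\sqrt2-\kappa)t}\sup_{B_{t+1}(X)}|\varphi|,\qquad0\le t\le d(X).
\end{equation}
Testing $\dv T=0$ with $X-q$ gives the monotonicity formula
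\begin{equation}\label{mono}
\sigma\pi\,\partial_R\Theta(q,R)=R^{-2}\int_{\partial B_R(q)}u_\rho^2+R^{-3}\int_{B_R(q)}P,
\end{equation}
where $u_\rho$ is the radial derivative. In particular $\Theta(q,R)\ge c$ for $q\in Z$ and $R\ge1$. The field $z^2(X-q)$ shows in the same way that $R^{-2}\int_{B_R(q)}z^2e$ is nondecreasing, because $\int_{B_R(q)}T(X-q,\nabla z^2)=\int_{B_R(q)}(R^2-|X-q|^2)T_{zz}\ge0$. Hence
\begin{equation}\label{sup}
\sup_{Z\cap B_R}z^2\le C+CR^{-2}\int_{B_{2R}}z^2e .
\end{equation}

Assume $\Theta_\infty\le2$, so that $\Theta(q,R)\le2$ for all $q$ and $R$. Let $r_j\to\infty$ and rescale $B_{r_j}(q_j)$ to $B_1$, possibly with a rotation. By Hutchinson and Tonegawa \cite{HT}, a subsequence of the rescaled measures $\sigma^{-1}r_j^{-2}e\,dX$ converges to a stationary integral varifold, which we call a \emph{limit at $(q_j,r_j)$}. In this convergence $P$ tends to zero, $T$ tends to the tangential projection, and $Z$ tends to the support. The multiplicity is odd almost everywhere on the boundary between the two limiting phases, and even almost everywhere else. A \emph{blow-down} is a limit at $(0,r_j)$. It is a cone of density $\Theta_\infty$.

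\begin{lemma}\label{cones}
A limit which is a cone, or is invariant in one direction, is a sum of at most two planes. Every limit is either a sum of two planes or a smooth properly embedded minimal surface of multiplicity one.
\end{lemma}

\begin{proof}
The cross-section is a geodesic net \cite{AA}. By parity, its density is $1$ or $2$ at each point. At a point of density $2$, equality in the monotonicity formula makes the varifold a cone about that point. It then consists of four half-planes whose unit conormals add up to zero, that is, of two planes. If there is no such point, the net is one great circle or at most two parallel lines. Tangent cones of limits are limits, so the second statement follows from the first and Allard's theorem.
\end{proof}

Thus $\Theta_\infty\in\{1,2\}$, and if $\Theta_\infty=1$ then $u$ is one dimensional \cite{Wang}.

\begin{lemma}\label{sheet}
There is $a\in(0,1)$ with the following property. Suppose the limit at $(q_j,r_j)$ is the plane $\{z=0\}$ with multiplicity one in $B_1$. Then for large $j$, $Z\cap B_{r_j/2}(q_j)$ is a graph $z=f(x)$ with $\sup|\nabla f|\to0$ and $[\nabla f]_{C^{0,a}}\le Cr_j^{-a}$. Near it $u$ converges smoothly to a one dimensional solution. The integrals in $z$ of $e$ and $\nabla u\otimes\nabla u$ across the graph equal $\sigma\sqrt{1+|\nabla f|^2}$ and $\sigma\sqrt{1+|\nabla f|^2}\,\nu\otimes\nu$ up to $O(r_j^{-a})$, where $\nu$ is the unit normal.
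\end{lemma}

\begin{proof}
All but the last sentence is the Allard type theorem of \cite{Wang}. For a small $a'>0$ and $L=r_j^{a'}$, it shows that in a cube of size $L$ about a nodal point, $Z$ is within $1/L$ of its tangent plane $\{t=0\}$. So $w=u\mp H(t)$ is $o(1)$ in the cube, is $O(1/L)$ on $\{t=0\}$, and solves $\Delta w=(W''(H)+o(1))w$. For small $\epsilon$, the function $\Psi=(2-e^{-t})H'(t)+\epsilon$ satisfies $-\Psi''+W''(H)\Psi\ge c>0$ on $t>0$. Comparison with $C\Psi(|t|)(L^{-1}+e^{-c'L}\sum_i\cosh c'X_i)$ gives $w=O(1/L)$ in $C^1$ on a smaller cube. Now integrate, use \eqref{decay}, and decrease $a$.
\end{proof}

\subsection{Integrals along vertical lines}

Suppose that over some region of the $x$-plane, $Z$ lies in a slab $|z|\le Ch$. We integrate in $z$ across the slab, stopping at distance $h$ from $Z$, or over all of $\R$ when this is possible. The number $h$ will always exceed a positive power of the size of the region, so by \eqref{decay} the boundary terms are smaller than any negative power of that size. We call such terms \emph{negligible} and do not write them. Denote by $A^\circ$ the trace-free part of a $2\times2$ matrix. For a weight $m(z)$ set
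\begin{gather*}
E_m=\int m\,(W+\tfrac12u_z^2)\,dz,\qquad N_m=\int m\,(\nabla'u\otimes\nabla'u)^\circ dz,\\
V_m=-\int m'u_z\nabla'u\,dz,\qquad g=\int T_{zz}\,dz,
\end{gather*}
and $E=E_1$, $N=N_1$. Thus $E_z$ is the first moment, not a derivative. We have $|N|\le g$, and $\dv T=0$ becomes
\begin{equation}\label{id}
\nabla E_m=V_m+\dv N_m,\qquad \dv V_m=\int m''T_{zz}\,dz .
\end{equation}
The choice $m=z^2/2$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\int\chi^2g\,dx\le C\int|\nabla\chi|^2z^2e\,dX .
\end{equation}
Discs are denoted by $D_r$. Fix a radial nonincreasing mollifier $\phi_r$ supported in $D_r$ and positive on $\overline{D_{r/2}}$. Then $\phi_r-\phi_{r/2}=\Delta\psi_r$, where $\psi_r=\psi(\cdot/r)\ge0$ is supported in $D_r$. By \eqref{id},
\begin{equation}\label{dyadic}
(\phi_r-\phi_{r/2})*E_m(x)=\Big(\psi_r*\int m''T_{zz}dz\Big)(x)+O\Big(r^{-2}\int_{D_r(x)}|N_m|\Big).
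\end{equation}

The next lemma is a linear form of integrality. Part (i) does not use $\Theta_\infty\le2$, and part (ii) is in the spirit of Allard's constancy lemma \cite{Allard}. Let $J=\int(\sqrt{2W}-|u_z|)^2dz$, so that $J\le2g$.

\begin{lemma}\label{integer}
(i) For each $x$ there is an integer $n(x)$, at most the number of zeros of $u(x,\cdot)$, with $|E-\sigma n|\le CJ$.

(ii) Let $\bar g=r^{-2}\int_{D_{2r}}g$ be small, and let $|\phi_r*E(0)-\sigma n_0|\le\sigma/2$ for an integer $n_0\le2$. Then $\int_{D_{r/2}}|E-\sigma n_0|\le Cr^2\bar g$.
\end{lemma}

\begin{proof}
(i) We have $E=J/2+\int\sqrt{2W}|u_z|dz$. Cut the line into unit intervals. If one of them contains a zero of $u_z$, it contributes at least $c\max W$ to $J$, because $|u_{zz}|\le C\sqrt W$ and the values of $W$ on it are comparable. It contributes at most $C\max W$ to $E$. On each component of the complement of these intervals, $u$ is monotone. There $\int\sqrt{2W}|u_z|$ equals $\sigma$ or $0$, according as $u$ changes sign or not, up to a multiple of the values of $W$ at the endpoints.

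(ii) Let $\chi$ be a cutoff in $D_{2r}$ equal to $1$ on $D_{3r/2}$. Since $\nabla E=\dv N$, the gradient of $E-\Delta^{-1}\dv\dv(\chi N)$ is $O(\bar g/r)$ in $D_r$. The weak $(1,1)$ bound for singular integrals gives
\[
|\{x\in D_r:|E(x)-\phi_r*E(0)|>t\}|\le Cr^2\bar g/t .
\]
Taking $t=C\bar g$ and using (i), we get $\phi_r*E(0)=\sigma n_0+O(\bar g)$. Taking $t=\sigma/4$, we get $|\{n\ne n_0\}\cap D_r|\le Cr^2\bar g$. Since $E\ge0$, this bounds the integral of $(\sigma n_0-E)_+$. The bound on the mean then controls the positive part.
\end{proof}

We need two more tools. The first is Delort's lemma \cite{Delort}. We write $\partial=\partial_{x_1}-i\partial_{x_2}$.

\begin{lemma}\label{delort}
Let $w_j\rightharpoonup w$ in $H^1$ of a disc. Suppose $\|Y_j-\nabla w_j\|_{L^2}\to0$ and $\dv Y_j\ge0$. Then $(\partial w_j)^2\to(\partial w)^2$ in distributions. Consequently, if $\mathbf b\cdot\nabla w_j$ converges strongly in $L^2$ for a continuous field $\mathbf b$, then $w_j\to w$ strongly in $H^1_{loc}(\{\mathbf b\neq0\})$.
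\end{lemma}

\begin{proof}
Changing $w_j$ by $o(1)$ in $H^1$, we may assume $\mu_j=\Delta w_j\ge0$. A logarithmic cutoff gives $\mu_j(D_t(x))\le C|\log t|^{-1/2}$. Locally $w_j$ is the potential of $\mu_j$ plus a smoothly convergent harmonic function. For the potential, $\int\chi(\partial w_j)^2=\iint k\,d\mu_jd\mu_j$, where $k$ is a multiple of the divided difference of the Cauchy transform of $\chi$. This kernel is bounded, and continuous off the diagonal, so the integral converges. The defect measure of $\nabla w_j\otimes\nabla w_j$ is therefore a multiple of the identity, which gives the last statement.
\end{proof}

The second tool is a majorant. Let $h\ge1$ be nondecreasing with $h(R)\le CR^{b_0}$ for $R\geq1$, let $0<b_1\le b_0$, and put
\begin{equation}\label{major}
\bar h(R)=\sup_{R'\ge1}h(R')\min\{(R/R')^{b_0},(R/R')^{b_1}\}.
\end{equation}
Then $h\le\bar h$, $\bar h/R^{b_1}$ is nondecreasing, and $\bar h/R^{b_0}$ is nonincreasing. Moreover,
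\begin{equation}\label{improve}
\limsup_{R\to\infty}\frac{h(\lambda R)}{\bar h(R)}\le1\ \text{ for all }\lambda>1\quad\Longrightarrow\quad h(R)\le CR^{b_1}.
\end{equation}
Indeed the hypothesis gives $h=o(\bar h)$, so large $R'$ do not contribute to \eqref{major}.

\section{Analysis of solutions near a double plane}\label{double}

We consider a sequence of rigid motions of $u$, and numbers $s=s_j\to\infty$ and $h=h_j$ with $h/s\to0$ and $h\ge cs^b$ for some $b>0$. The index $j$ is dropped. We assume that $Z\cap B_{Ls}\subset\{|z|\le Ch\}$ and that the limit at $(0,s)$ has multiplicity two in $B_L$. Let $\hat e$ be the image of $\sigma^{-1}s^{-2}e\,dX$ on $B_{Ls}$ under $(x,z)\mapsto(x/s,z/h)$.

\begin{proposition}\label{lin}
The following hold along a subsequence.
\begin{enumerate}
\item[(i)] $E_z(s\,\cdot)/(2\sigma h)$ converges weakly to a harmonic function $c$ on $D_L$.
\item[(ii)] Suppose $c=0$. There is a subharmonic $f\ge0$ in $H^1_{loc}(D_L)$, with $(\partial f)^2$ holomorphic, such that $\hat e$ converges to the sum of the lifts of Lebesgue measure to the graphs of $f$ and $-f$. If $(x_j,z_j)\in Z$ and $x_j/s\to x\in D_L$, then $\limsup|z_j|/h\le f(x)$.
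\item[(iii)] Suppose there are points $O=O_j$ in $\{z=0\}$ with
\[
\int_{B_{Ls}}((X-O)\cdot\nabla u)^2=o\big(h^2(s+|O|)^2\big).
\]
Let $\cD$ be the limit of the operators $((sx-O)\cdot\nabla-s)/(s+|O|)$. Then $c$ is affine and $\cD c=0$. If $c=0$, then $\cD f=0$ and $f$ is the absolute value of an affine function.
\end{enumerate}
\end{proposition}

\begin{proof}
All statements below are uniform for $x/s$ in compact subsets of $D_L$, and $\chi\ge0$ is a cutoff at scale $s$.

\textit{Step 1. The picture at scale $h$.} By \eqref{cacc} with a logarithmic cutoff,
\[
\int_{D_r(x)}g\le Ch^2/\log(s/r)\qquad\text{for }h\le r\le\epsilon s .
\]
So the sum of $r^{-2}\int_{D_r(x)}g$ over dyadic $r\in[h,\epsilon s]$ tends to zero. By \eqref{id}, $\Delta E_z=\dv\dv N_z$ with $|N_z|\le Chg$, which proves (i). Summing \eqref{dyadic} for $m=1$ and $m=z$, we get
\[
\phi_h*E\to2\sigma,\qquad \phi_h*E_z(x)=2\sigma h\,c(x/s)+o(h).
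\]
Any limit at $((x,0),h)$ has horizontal tangent planes. It is therefore a sum of two horizontal planes, and when $c=0$ they are symmetric about $\{z=0\}$.

Assume $c=0$. With $m=z_+$ define
\[
\tilde f=\sigma^{-1}\phi_h*E_m,\qquad p=\sigma^{-1}\phi_h*V_m,\qquad\tilde g(x)=h^{-2}\int_{D_h(x)}g=o(1).
\]
The two planes are at heights $\pm\tilde f(x)+o(h)$. In particular
\begin{equation}\label{height}
|z|=\tilde f(x)+o(h)\quad\text{on }Z .
\end{equation}
By \eqref{id},
\[
|p|^2\le C\tilde g,\qquad|p-\nabla\tilde f|\le C\tilde g,\qquad\sigma\dv p=\phi_h*T_{zz}(\cdot,0)\ge0 .
\]
Hence $\|p\|_{L^2}\le Ch$, $\|p-\nabla\tilde f\|_{L^2}=o(h)$, and $\tilde f(s\,\cdot)/h$ converges weakly in $H^1_{loc}$ to a subharmonic $f\ge0$. This identifies the limit of $\hat e$. Since $m''\ge0$, \eqref{dyadic} gives $\tilde f\le\sigma^{-1}\phi_{\epsilon s}*E_m+o(h)$. Letting $\epsilon\to0$ yields the last assertion of (ii).

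\textit{Step 2. The slope is constant at scale $h$.} Fix a small $\theta>0$. The function $\dv p$ has integral $O(h)$ and is negligible where $\tilde f\ge\theta h$. So $\int\chi\tilde f\dv p=o(h^2)$. Testing $\dv p\ge0$ with $\chi\min(\tilde f,\theta h)$ gives
\begin{equation}\label{thin}
\int_{\{\tilde f\le\theta h\}}\chi|p|^2\le C\theta h^2+o(h^2).
\end{equation}
For $m=z_+^2/2$, \eqref{height} gives $\phi_h*V_m=\sigma\tilde fp+o(h\sqrt{\tilde g})$. By \eqref{id},
\begin{equation}\label{energy}
\int\chi\,\phi_h*\!\int_0^\infty T_{zz}dz=-\sigma\int\tilde f\,p\cdot\nabla\chi+o(h^2)=\sigma\int\chi|p|^2+o(h^2).
\end{equation}
Also $\phi_h*\int_0^\infty u_z^2dz$ is bounded, and tends to $\sigma$ where $\tilde f\ge\theta h$. Expanding the square, using \eqref{thin} and \eqref{energy}, and letting $\theta\to0$, we obtain
\begin{equation}\label{square}
\int\chi(x)\int\phi_h(x-y)\int_0^\infty\big(P+|\nabla'u+p(x)u_z|^2\big)(y,z)\,dz\,dy\,dx=o(h^2).
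\end{equation}
The same holds in $\{z<0\}$, with its own field $p$ and the same limit $f$.

\textit{Step 3. The Hopf differential.} By \eqref{thin} and \eqref{square}, the part of $\phi_h*N$ coming from $\{z>0\}$ is $\sigma(p\otimes p)^\circ+o(h^2)$ in $L^1$. Lemma \ref{delort} shows that $(s/h)^2N(s\,\cdot)\to2\sigma(\nabla f\otimes\nabla f)^\circ$ in distributions. Since $\dv N=\nabla E$, it remains to prove $\int\chi|E-2\sigma|=o(h^2)$.

We have $(\sqrt{2W}-|u_z|)^2\le C(P+|\nabla'u+pu_z|^2+|p|^4u_z^2)$ and $\sup|p|\to0$, so $\int\chi J=o(h^2)$. Where $\tilde f\ge\theta h$, Lemma \ref{sheet} at scale $\theta h$ shows that $u(x,\cdot)$ has exactly two zeros and makes two full transitions. Thus $2\sigma\le E\le2\sigma+CJ$ there. On the rest we apply Lemma \ref{integer}(ii) with $r=h$. By \eqref{thin} and \eqref{square}, the contribution is at most $C\theta h^2+o(h^2)$. This proves (ii).

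\textit{Step 4. The conical case.} For $m=z$ or $m=z_+$,
\[
-\int m'u_z\,(X-O)\cdot\nabla u\,dz=(x-O)\cdot V_m-E_m+O(hg).
\]
This gives $\cD c=0$. When $c=0$ it also gives, after mollification, $\cD(\tilde f(s\,\cdot)/h)\to0$ strongly in $L^2_{loc}$. The holomorphic functions $\partial c$ and $(\partial f)^2$ are then constant on the characteristic lines of $\cD$, hence constant. So $c$ is affine, and the subharmonic function $f$ is affine or has the form $|\ell|+\text{const}$, with $\ell$ affine and vanishing on a line that meets $D_L$. By Lemma \ref{delort} the convergence is strong in $H^1_{loc}$ away from at most one point. There \eqref{energy} yields $f\Delta f=0$, so the constant is zero.
\end{proof}

\section{Uniqueness of the blow-down}\label{unique}

From here until Section \ref{end} we assume $\Theta_\infty=2$.

\begin{proposition}\label{rate}
The blow-down $\cC$ of $u$ is unique, and there is $\gamma>0$ such that $\dist(X,\cC)\le C(1+|X|)^{1-\gamma}$ on $Z$.
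\end{proposition}

Write $\Theta(R)=\Theta(0,R)$, $\xi=X\cdot\nabla u$, and
\[
\delta(R)=2-\Theta(R),\qquad\eta(R)^2=R^{-4}\int_0^R\rho^4\Theta'(\rho)\,d\rho .
\]
By \eqref{mono}, $C\eta(R)^2$ bounds $R^{-4}\int_{B_R}\xi^2$, $R^{-2}\int_{B_{R/2}}P$ and $\Theta(R)-\Theta(R/2)$. If $\varphi$ is locally Lipschitz and homogeneous of degree two, put $M_\varphi(R)=R^{-4}\int_{B_R}\varphi e$. The field $\varphi X$ gives
\begin{equation}\label{drift}
RM_\varphi'=R^{-4}\Big(R\int_{\partial B_R}\varphi u_\rho^2+\int_{B_R}\varphi P-\int_{B_R}\xi\,\nabla u\cdot\nabla\varphi\Big).
\end{equation}
The proposition follows from an inequality of \L ojasiewicz type.

\begin{lemma}\label{loj}
For large $R$ we have $\delta(R)\le C(\eta(100R)^2+R^{-a/2})$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{rate}]
The function $\bar\delta=\delta+\eta^2$ satisfies $R\bar\delta'=-4\eta^2$. Since $\delta$ is nonincreasing, Lemma \ref{loj} gives $\bar\delta\le-CR\bar\delta'+CR^{-a/2}$. So $\delta$ and $\eta$ decay like a power of $R$. By \eqref{drift}, $|RM_\varphi'|\le C(R\Theta'+\eta)$, so every $M_\varphi$ converges at a power rate. This determines $\cC$. Now take $\varphi=\dist(\cdot,\cC)^2$, and note that a nodal point at distance $t\ge2$ from $\cC$ contributes at least $ct^4$ to $\int\varphi e$.
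\end{proof}

\subsection{Approximation of each wing by a plane}

Let $R=R_j\to\infty$, and let $O$ be the origin. A \emph{frame} consists of orthonormal coordinates centered at $O$, a point $q$ on the $x_2$-axis, a radius $s$ with $R/4\le s+|q|\le2R$, and a slope $\alpha$. We put $h=\alpha s$ and define $\hat e$ as in Section \ref{double}, centered at $q$. The frame is \emph{$\kappa$-accurate} if $Z\cap B_{10s}(q)\subset\{|z|\le11h\}$ and if $\hat e$ is within $\kappa$ of the measure of the graphs $\pm|x_1|$, in a fixed metric for weak convergence over $D_9$.

Consider $o(1)$-accurate frames with $\alpha\to0$ and $h\ge R^{1/2}$. There are four wings. We describe the one in $\{x_1>0,z>0\}$. Let $U$ and $U'$ be the discs with center $q+(s,0)$ and radii $0.9s$ and $0.8s$, and let $\theta=1/100$. Necks may still be attached to the wing, so we truncate it.

\begin{lemma}\label{wing}
There is a function $v$ on $U$ with $\sup|\nabla v|\to0$ and $\int_U(|\nabla v|^2+s^{-2}v^2)=o(h^2)$ such that the following hold. Outside $\Sigma=\{v\le-\theta h\}$, the set $Z\cap\{z>0\}$ is the graph of $\alpha x_1+v$, and Lemma \ref{sheet} applies to it at scale $\theta h$. For some affine $\ell$ vanishing at $O$,
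\[
\int_{U'}|\nabla(v-\ell)|^2+s^{-2}(v-\ell)^2\le C\beta,\qquad\beta:=R^{-2}\int_{B_{10s}(q)}\xi^2+s^2h^{-a}.
\]
\end{lemma}

\begin{proof}
Let $\zeta=z-\alpha x_1$. By Step 1 of Proposition \ref{lin} and Lemma \ref{sheet}, the part of $Z$ in $\{\zeta>-5\theta h\}$ is a graph $z=f_+(x)$ of slope $o(1)$ over an open set. Choose a smooth convex $G$ with $G(t)=t$ for $t\ge-2\theta h$ and $G'(t)=0$ for $t\le-3\theta h$. Let $v=G(f_+-\alpha x_1)$, extended by a constant. Then $v(s\,\cdot)/h$ is bounded and tends to zero in $L^2$, on a disc slightly larger than $U$.

Put $V_i=\sigma^{-1}\int G'(\zeta)T(e_i,\nabla\zeta)\,dz$ for $i=1,2$. Then $\sigma\dv V=\int G''(\zeta)T(\nabla\zeta,\nabla\zeta)\,dz$. After a negligible correction, $\dv V$ is nonnegative and vanishes outside $\Sigma$. Set
\[
S(p)=\sqrt{1+|p|^2}\Big(I-\frac{p\otimes p}{1+|p|^2}\Big),\qquad A(p)=S(\alpha e_1+p)\,p .
\]
Lemma \ref{sheet} gives
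\begin{equation}\label{V}
V=S(\nabla f_+)\nabla v+O(h^{-a})=A(\nabla v)+o(|\nabla v|)1_\Sigma+O(h^{-a}).
\end{equation}
Testing $\dv V\ge0$ with $\chi^2(v+3\theta h)$ shows first that $\|\chi\nabla v\|_{L^2}=O(h)$. Since the weak limit is zero, the same test then gives $o(h)$. Lemma \ref{sheet} also gives
\begin{equation}\label{rad}
x\cdot\nabla v-v=O(h)1_\Sigma+w_0,\qquad\int_Uw_0^2\le CR^2\beta .
\end{equation}

For a disc $D\subset U$ of radius $r$, let $\cE(D)$ be the minimum of $\int_D|\nabla(v-\ell)|^2+r^{-2}(v-\ell)^2$ over affine $\ell$ vanishing at $O$. By the Poincar\'e inequality, $\cE(D)=o(\min(h,r)^2)$. Let $t(x)=\dist(x,\partial U)$ and $D^x=D_{t(x)/4}(x)$. It suffices to show $\sup_xt(x)^2\cE(D^x)\le Cs^2\beta$.

Suppose not. Choose $x$ attaining half of the supremum, and let $D=D^x$, with radius $r$. Covering $2D$ by boundedly many discs $D^y$, we find
\[
\beta\ll\cE:=\cE(2D)\le C\cE(D).
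\]
Along the segment from $x$ to the center of $U$ we have $\cE(D^y)\le C(t(x)/t(y))^2\cE$. Comparing the minimizers on a chain of such discs shows that the minimizer $\ell$ for $2D$ is $o(h)$ on $2D$. Its gradient is $o(1)$.

Let $w=(v-\ell)/\sqrt{\cE}$, with $2D$ rescaled to the unit disc. It is bounded in $H^1$, and $|w|\ge ch/\sqrt{\cE}\to\infty$ on $\Sigma$. The Sobolev inequality in $L^4$ gives $|\Sigma\cap2D|=o(r^2\cE/h^2)$. By \eqref{V}, the field $Y=r(V-A(\nabla\ell))/\sqrt{\cE}$ is $\nabla w+o(1)$ in $L^2$. Its divergence is nonnegative and supported in $\Sigma$. Testing with $\chi\min(1,C|w|\sqrt{\cE}/h)$ shows that this divergence tends to zero. So the weak limit of $w$ is harmonic.

By \eqref{rad}, $\cD w\to0$ strongly in $L^2$, where $\cD$ is the operator of Proposition \ref{lin} associated with $2D$ and $O$. Its vector field does not vanish on the disc. Hence the limit is affine and annihilated by $\cD$, and by Lemma \ref{delort} the convergence is strong in $H^1_{loc}$. This gives $\cE(D)=o(\cE)$, a contradiction.
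\end{proof}

\subsection{Proof of Lemma \ref{loj}}

Write $\eta^2=\eta(100R)^2+R^{-a/2}$, and suppose $\eta^2/\delta(R)\to0$ along $R=R_j\to\infty$. Choose the plane $\{z=0\}$ to minimize $\alpha^2:=M_{z^2}(R)$. We first assume $\alpha\to0$.

\textit{Step 1. The first frame.} By \eqref{drift}, $|RM_{z^2}'|\le C(R\Theta'+\eta\sqrt{M_{z^2}})$ on $[R,40R]$. So \eqref{sup} gives $|z|\le C(\alpha+\eta)R$ on $Z\cap B_{20R}$. Then \eqref{cacc} and Lemma \ref{integer}(ii) give $\delta(R)\le C(\alpha+\eta)^2$, and therefore $\eta=o(\alpha)$.

Apply Proposition \ref{lin} with $s=R$ and $h=\alpha R$. The function $c$ is linear. It vanishes because $\int_{B_R}zx_ie=0$ by minimality. The function $f$ is the absolute value of a linear function, and $2\sigma\int_{D_1}f^2=1$. After rotating about the $z$-axis and multiplying $\alpha$ by a constant, we have an $o(1)$-accurate frame with $q_0=O$, $s_0=R$ and $\alpha_0=\alpha$.

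\textit{Step 2. The four planes nearly share a line.} By the Hardy-Littlewood inequality, there is $\rho_0\in[R/4,R/2]$ with
\begin{equation}\label{shell}
\int_{B_{100R}\cap\{||X|-\rho_0|<t\}}\xi^2\le C\eta^2R^3t\qquad\text{for all }t>0 .
\end{equation}
We construct frames with $s_i=2^{-i}R$, $|q_i|=\rho_0$ and $\alpha_i=(1+o(1))\alpha$, which are $o(1)$-accurate uniformly in $i$, for as long as $s_i\ge\eta R/\alpha$. In this range $h_i\ge c\eta R\ge R^{1/2}$. By \eqref{shell},
\[
\int_{B_{10s_i}(q_i)}\xi^2\le C(\eta/\alpha)h_i^2R^2,
\]
so Proposition \ref{lin}(iii) applies.

The frame with $i=1$ is a restriction of the first one. Suppose the $i$-th frame is $\kappa$-accurate for a small fixed $\kappa$, where $i=i_j$ is arbitrary and $\alpha/2\le\alpha_i\le2\alpha$. A small rotation about $O$ removes $c$, and then $f=|\ell|$ with $\cD f=0$. By $\kappa$-accuracy, $\ell$ is close to $\pm x_1$. Hence the limit is that of a pair of planes through $O$. This pair defines an $o(1)$-accurate frame of radius $s_{i+1}$, with $|q_{i+1}|=\rho_0$ and $|q_{i+1}-q_i|\le s_i/10$.

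For each wing, Lemma \ref{wing} gives a plane through $O$, with unit normal $n_i$, and $\beta\le C\eta^2Rs_i$. Two consecutive planes approximate the same piece of $Z$ on a set of area at least $cs_i^2$. Therefore
\[
|n_{i+1}-n_i|\le C\eta\sqrt{R/s_i},\qquad|(n_{i+1}-n_i)\cdot X|\le C\eta\sqrt{Rs_i}\quad\text{on }B_{s_i}(q_i).
\]
The first inequality gives $|n_i-n_0|\le C\sqrt{\eta\alpha}=o(\alpha)$. The angle between the two planes on one side is $(2+o(1))\alpha_i$, so $\alpha_i=(1+o(1))\alpha$ and the induction closes.

At the last index $|n_i\cdot q_i|\le C\alpha s_i\le C\eta R$. Summing the second inequality, we find a unit vector $\mathbf a=q_i/\rho_0$ such that
\begin{equation}\label{pole}
|n_0\cdot\mathbf a|\le C\eta\quad\text{for each of the four wings.}
\end{equation}
In the first frame, $\mathbf a\to\pm e_2$ and its vertical component is $o(\alpha)$.

\textit{Step 3. A lower bound for the energy.} Use spherical coordinates $(\rho,\vartheta,\varphi)$ with pole $\mathbf a$. Subscripts refer to the corresponding unit vectors. Fix a nonzero cutoff $\chi\ge0$ supported in $(1/2,1)$ with $\chi'^2\le C\chi$, evaluated at $\rho/R$. For $\vartheta_0\in[\pi/3,2\pi/3]$, let $y=\vartheta$ if $\vartheta<\vartheta_0$ and $y=\vartheta-\pi$ otherwise. Test $\dv T=0$ with $\chi\rho y\,e_\vartheta$. Since $T_{\vartheta\vartheta}+T_{\varphi\varphi}=e+P+u_\rho^2$, we get
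\[
\pi\int\chi\rho\oint(e-u_\vartheta^2)\,dl\,d\rho=\int\chi\big(e+P+u_\rho^2-(1-y\cot y)T_{\varphi\varphi}\big)-\frac\rho R\chi'yu_\rho u_\vartheta ,
\]
where $\oint$ is taken over the circle $\{|X|=\rho,\ \vartheta=\vartheta_0\}$. Now $1-y\cot y\ge y^2/3$ and $T_{\varphi\varphi}\ge u_\vartheta^2$, so the last term can be absorbed. The right side is at most
\[
\int\chi e+C\eta^2R^2\le2\pi\sigma\int\chi\rho\,\Theta(\rho)\,d\rho+C\eta^2R^2 .
\]

Inside the slab $|z|\le Ch$, the cone $\{\vartheta=\vartheta_0\}$ projects to within $O(\alpha h)$ of two rays. By Lemma \ref{wing} and Fubini's theorem, for at least half of the angles $\vartheta_0$ the four functions $v$ are $o(h)$ on these rays for $R/2\le\rho\le R$. The cone then avoids the sets $\Sigma$. Each circle crosses four full layers, so $\oint e\,dl\ge4\sigma$. Moreover $u_\vartheta^2\le Cu_\rho^2+C(\mathbf a\cdot\nabla u)^2$. By \eqref{pole} and Lemmas \ref{sheet} and \ref{wing}, the integral of $u_\vartheta^2$ over the union of these cones is at most $C\eta^2R^2$. Averaging in $\vartheta_0$, we obtain
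\[
\int\chi\rho\,(2-\Theta(\rho))\,d\rho\le C\eta^2R^2 .
\]
Thus $\delta(R)\le C\eta^2$, a contradiction.

\textit{Step 4. The case $\alpha\ge c>0$.} By Lemma \ref{cones}, the limit at $(0,R)$ is a pair of distinct planes. Call a frame accurate if $u$ is close to such a pair in the varifold sense in $B_{10s}(q)$. By \eqref{shell}, each limit at $(q_i,s_i)$ with $s_i\ge\eta R$ is a cone about the limit of $O$, or is invariant in the direction of $O$. So Lemma \ref{cones} replaces Proposition \ref{lin} in Step 2. By Lemma \ref{sheet}, each wing is a graph of slope $o(1)$ over the whole disc $U$ in its own half-plane. The proof of Lemma \ref{wing} applies in the coordinates of that half-plane, with slope $0$, $h=s$ and $\Sigma=\emptyset$. Step 3 is unchanged, and now every $\vartheta_0$ is admissible. \ \rule{0.5em}{0.5em}

\section{Analysis of catenoid type solutions}\label{cat}

In this section $\cC$ is the plane $\{z=0\}$ with multiplicity two. By parity we may assume $u\to1$ on both sides of it. We use polar coordinates $(r,\vartheta)$ for $x$, and $u_\vartheta=\partial u/\partial\vartheta$.

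\begin{proposition}\label{catprop}
After a translation, \eqref{asy} holds with some $k>\sqrt2/2$. Moreover, for some $\theta>0$,
\[
u_r=-kr^{-1}|u_z|+O(r^{-1-\theta}),\qquad u_\vartheta=O(r^{-1-\theta})\qquad\text{in }\{z\ge0\}.
\]
\end{proposition}

\subsection{Slow growth of the ends}

\begin{lemma}\label{slow}
The function $h(R)=1+\sup_{Z\cap B_R}|z|$ is $O(R^\kappa)$ for every $\kappa>0$.
\end{lemma}

\begin{proof}
Form $\bar h$ as in \eqref{major} with $b_0=1-\gamma$ and $b_1=\kappa$. Apply Proposition \ref{lin} with $s=R_j\to\infty$, $h=\bar h(R_j)$ and every $L$. The harmonic function $c$ grows sublinearly, so it is constant, and a vertical translation removes it. The subharmonic function $f\geq0$ grows sublinearly too, so the mean of $|\nabla f|^2$ on $D_L$ tends to zero. Hence the entire function $(\partial f)^2$ vanishes. So $f$ is constant, and $|c|+f\le1$. By Proposition \ref{lin}(ii), the hypothesis of \eqref{improve} holds.
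\end{proof}

Let $\langle x\rangle=1+|x|$. We write $A=O^*(B)$ if $|A|\le C_\kappa\langle x\rangle^\kappa B$ for all $\kappa>0$, with $R$ in place of $\langle x\rangle$ for quantities at scale $R$. Vertical integrals are now over $\R$. Put
\begin{gather*}
\mu=T_{zz}(\cdot,0)>0,\qquad F=\sigma^{-1}E_{z_+},\qquad V=V_{z_+},\\
\omega(x)=\langle x\rangle^{-2}+\sup_{t\ge1}t^{-2}\int_{D_t(x)}g .
\end{gather*}
By \eqref{cacc}, Lemma \ref{integer} and $\dv V=\mu$,
\begin{equation}\label{total}
\int_{D_R}(g+\omega+|E-2\sigma|+\mu)=O^*(1).
\end{equation}
By \eqref{dyadic}, $\phi_t*E_z(x)$ converges as $t\to\infty$. The limit is independent of $x$, since the gradient is $O^*(1/t)$. We make it zero by a vertical translation. Then \eqref{dyadic} gives
\begin{equation}\label{unit}
\phi_1*E=2\sigma+O^*(\omega),\qquad\phi_1*E_z=O^*(\omega).
\end{equation}

Define
\[
K(x)=\frac1{2\pi}\int\frac{x-y}{|x-y|^2}\,\mu(y)\,dy .
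\]
Since $\mu$ is bounded, $\int_{D_R}|K|^2=O^*(1)$. We have $V=\sigma\nabla F-\dv N_{z_+}$ and $\dv V=\mu$. By Liouville's theorem,
\begin{equation}\label{leray}
V=K-\mathbb P\dv N_{z_+},\qquad\sigma F=\mathcal U+\Delta^{-1}\dv\dv N_{z_+},
\end{equation}
where $\mathbb P$ is the projection onto divergence free fields and $\mathcal U$ is a primitive of $K$. The kernels acting on $N_{z_+}$ are homogeneous of degrees $-3$ and $-2$. All derivatives of $N_{z_+}$ are $O^*(\omega)$, because $\nabla'u$ solves the linearized equation. Hence
\begin{equation}\label{VK}
V=K+O^*(\omega),\qquad\sigma F=\mathcal U+O^*(\omega).
\end{equation}
The same holds for $u(x,-z)$, with the same $K$.

Given $\theta>0$, call $x$ \emph{$\theta$-good} if $|x|$ is large and $\omega(x)\le|x|^{-\theta}$. The values of $\omega$ on a unit disc are comparable. By \eqref{total}, the remaining points with $|x|\sim R$ are covered by $O^*(R^\theta)$ unit discs.

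\begin{lemma}\label{good}
At a $\theta$-good point, $u(x,\cdot)$ has exactly two zeros $f_-<0<f_+$, and:
\begin{enumerate}
\item[(a)] $f_\pm=\pm F+O^*(\omega^{1/2})$ and $u=H(|z|-f_+)+O^*(\omega^{1/4})$;
\item[(b)] $\nabla'u=\mp\sigma^{-1}Ku_z+O^*(\omega^{3/4})$ in $L^2(\{\pm z>0\})$;
\item[(c)] both $2\sigma-E$ and $e^{-2\sqrt2f_+}$ are at most $C\mu+O^*(\omega^{5/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon=\omega(x)$ and $L=h(2|x|)+\log^2|x|=O^*(1)$. The region $|z|>L$ is negligible. On $D_{4L}(x)\times\R$, the nonnegative functions $P$ and $|\nabla'u|^2$ have integrals $O^*(\epsilon)$ and bounded derivatives of all orders. By interpolation,
\[
\mathcal H:=W-\tfrac12u_z^2=P+\tfrac12|\nabla'u|^2
\]
is $O^*(\epsilon)$ in $C^1$, and $\nabla'u$ is $O^*(\sqrt\epsilon)$ in $C^1$. So in this cylinder $Z$ is a union of $n$ graphs $z=f_i$ of slope $O^*(\sqrt\epsilon)$.

Define $l$ by $e^{-\sqrt2l}=\epsilon^{1/4}$. For $|z-f_i|\le l$ we have $u_z^2=2W(1+O^*(\sqrt\epsilon))$, and $u$ stays monotone for $|z-f_i|\le3l/2$. With \eqref{decay} this gives $E=\sigma n+O^*(\sqrt\epsilon)$ and $E_z=\sigma\sum f_i+O^*(\sqrt\epsilon)$ near $x$. By \eqref{unit}, $n=2$ and $f_++f_-=O^*(\sqrt\epsilon)$, and (a) follows.

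The equation gives
\[
\nabla'\mathcal H=-u_z^2\,\partial_z(\nabla'u/u_z)+(\Delta'u)\nabla'u,\qquad\partial_z\mathcal H=u_z\Delta'u .
\]
By the first identity, $\nabla'u+u_z\nabla f_\pm=O^*(\epsilon/|u_z|)=O^*(\epsilon^{3/4})$ for $|z-f_\pm|\le l$. Elsewhere both terms are $O^*(\epsilon^{3/4})$ by \eqref{decay} and \eqref{jac}. Multiplying by $u_z$, integrating, and using \eqref{VK}, we find $\sigma\nabla f_\pm=\pm K+O^*(\epsilon^{3/4})$. This proves (b).

Let $v_0=1+u(x,z_0)$ be the minimum of $1+u(x,\cdot)$. Then $E\ge2\sigma-Cv_0^2$ and $\mathcal H(x,z_0)\ge cv_0^2$. By \eqref{decay}, $e^{-\sqrt2f_+}\le Cv_0$, and $e^{-\sqrt2d}\le Cv_0$ on the segment from $(x,0)$ to $(x,z_0)$. By the second identity and \eqref{jac}, $\mathcal H$ varies by $O^*(\sqrt\epsilon\,v_0^{3/2})$ on this segment. Since $\mu\ge\mathcal H(\cdot,0)$, Young's inequality gives $v_0^2\le C\mu+O^*(\epsilon^2)$, and (c) follows.
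\end{proof}

\subsection{The balancing formula and the necks}

\begin{lemma}\label{flux}
The flux $\int_{\R^2}\mu$ is finite.
\end{lemma}

\begin{proof}
Fix $\theta=1/4$. Consider a line $\Gamma=\{n\cdot x=t\}$ all of whose points are $\theta$-good, and let $\Omega=\{n\cdot x>t\}$. The attraction between the two sides is
\[
I(\Gamma)=\frac1{2\pi}\int_\Omega\int_{\R^2\setminus\Omega}\frac{n\cdot(x-y)}{|x-y|^2}\,\mu(y)\mu(x)\,dy\,dx,
\]
and its integrand is positive. The tensor $(E-2\sigma)I-N$ is divergence free, while $\dv(K\otimes K)^\circ=\mu K$. Integrate both identities over $\Omega$ against $\chi(x/\rho)n$, and let $\rho\to\infty$. By \eqref{total}, the terms containing $\nabla\chi$ are $O^*(1/\rho)$. So is the contribution of $\Omega\times\Omega$, by antisymmetry. Hence, as limits of the cut-off integrals,
\[
\int_\Gamma(E-2\sigma-N_{nn})=0,\qquad\int_\Gamma(K\otimes K)^\circ_{nn}=-I(\Gamma).
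\]
On $\Gamma$, Lemma \ref{good}(b) gives $N=2\sigma^{-1}(K\otimes K)^\circ+O^*(\omega^{5/4})$. With (c) we obtain
\begin{equation}\label{balance}
I(\Gamma)\le C\int_\Gamma(\mu+\omega^{9/8}).
\end{equation}

Now average over $n\in S^1$ and $t\in[R,2R]$. The proportion of lines containing a point that is not good is $O^*(R^{\theta-1})$. Put $G(R)=\int_{|x|>R}\mu/|x|$, which is finite by \eqref{total}. For a given $x$ with $|x|>8R$, at least a quarter of all the lines are good and satisfy $n\cdot x\ge|x|/2$. So \eqref{balance} yields
\[
G(8R)\int_{D_{R/2}}\mu\le CG(R)+CR^{-1-\theta/10}.
\]
If the flux were infinite, we would have $G(8R)\le G(R)/100+R^{-1-\theta/10}$ for large $R$. Then $G(R)\le CR^{-1-\theta/10}$, which makes the flux finite.
\end{proof}

Let $k=(2\pi\sigma)^{-1}\int\mu>0$. Since $\mu$ is positive, bounded and integrable, its logarithmic potential satisfies
\begin{equation}\label{pot}
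\mathcal U=(\sigma k+o(1))\log|x|,\qquad\mathcal U\le\sigma k\log\langle x\rangle+C .
\end{equation}
This use of the potential follows \cite{CL}; see also \cite{FS}.

\begin{lemma}\label{nonecks}
For some $\theta>0$, every large $x$ is $\theta$-good. Moreover $k>\sqrt2/2$.
\end{lemma}

\begin{proof}
Let $|x|=R$ and $1\le t\le\sqrt R$. Apply \eqref{id} with $m=(z-z_0)_+$ and a cutoff on $D_{2t}(x)$. Using Lemma \ref{good}(b) at the $\theta$-good points, we get
\begin{equation}\label{level}
\sup_{z_0}\int_{D_t(x)}T_{zz}(\cdot,z_0)\le\frac Ct\int_{D_{2t}(x)}|K|+O^*(R^{-\theta/4}+R^\theta/t).
\end{equation}
For $\theta=1/4$ and $t=\sqrt R$, the right side tends to zero by Lemma \ref{flux}.

Fix a small $\epsilon>0$. Let $m\geq0$ be a cutoff at scale $\log R$ that equals $1$ for $|z|\le(k-2\epsilon)\log R$ and vanishes for $|z|\ge(k-\epsilon)\log R$. At good points $f_\pm=\pm(k+o(1))\log R$, by \eqref{VK} and \eqref{pot}. Hence $\phi_{\sqrt R}*E_m(x)\to0$. Now sum \eqref{dyadic} over the dyadic radii between $\log R$ and $\sqrt R$. By \eqref{level}, each of the $O(\log R)$ terms is $o(1/\log R)$. So the average of $E_m$ at scale $\log R$ tends to zero. By the lower density bound, $Z$ has no point $(x,z)$ with $|z|\le(k-3\epsilon)\log R$. Therefore
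\begin{equation}\label{mu}
d(x,0)\ge(k-o(1))\log|x|,\qquad\mu\le|x|^{-2\sqrt2k+o(1)} .
\end{equation}

It follows that $|K|\le C|x|^{-4\theta}$ for some small $\theta>0$. Use \eqref{level} with this $\theta$ and $t=R^{2\theta}$, and integrate in $z_0$. We get $\int_{D_t(x)}g=O^*(R^{-\theta/4})$. With \eqref{total}, $\omega(x)=O^*(R^{-\theta/4})$, which is the first claim. Now $\omega^{9/8}$ is integrable, so by Lemma \ref{good}(c), $e^{-2\sqrt2f_+}$ is integrable at infinity. Since $f_+\le k\log|x|+C$, this forces $2\sqrt2k>2$.
\end{proof}

\subsection{Proof of Proposition \ref{catprop}}

Below, $\theta>0$ is small and may decrease from line to line. By \eqref{mu}, $\mu=O(r^{-2-\theta})$, so $K=\sigma kx/r^2+O(r^{-1-\theta})$.

Let $\varphi$ be $u_{x_1}$, $u_{x_2}$ or $u_\vartheta$, and put $A(R)=R^{-10}+\sup\{|\varphi|:R/2\le r\le2R\}$. We claim that
\begin{equation}\label{proj}
\varphi(x,z)=\sigma^{-1}\Big(\int_0^\infty\varphi u_z\,dz\Big)u_z+O(r^{-\theta}A(r))\qquad\text{for }z\ge0 .
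\end{equation}
Indeed, over $D_{\log^2r}(x)$ and for $z\ge0$, we have $u=H(z-f_+(x))+O(r^{-\theta})$. Cut $\varphi$ off near $z=0$. By \eqref{jac}, the result solves the equation linearized at $H(z-f_+(x))$, with an error $O(r^{-\theta}A)$ in $L^2(dz)$. The operator $-\partial_z^2+W''(H)$ is at least $3/2$ on the orthogonal complement of $H'$. So the $L^2(dz)$ norm $n$ of the orthogonal component satisfies $-\Delta n+\frac32n\le Cr^{-\theta}A$. The maximum principle and interior estimates give \eqref{proj}.

For $\varphi=\nabla'u$ the integral in \eqref{proj} is $-V$, and $V-K=O^*(A^2+r^{-2})$ by \eqref{leray}. Starting from $A=O(r^{-\theta})$, each use of \eqref{proj} improves the exponent by a fixed amount, until $A=O(1/r)$. Thus
\begin{equation}\label{grad}
\nabla'u=-kr^{-2}x\,u_z+O(r^{-1-\theta})\qquad\text{for }z\ge0 .
\end{equation}
Integrating, $f_+=k\log r+b+O(r^{-\theta})$, and \eqref{asy} follows from Lemma \ref{good}(a). Consequently $N_{z_+}$ is a rotationally equivariant tensor plus $O(r^{-2-\theta})$, and by interpolation the same holds for its first two derivatives. The divergence of the equivariant part is a gradient. So \eqref{leray} gives $V=K+O(r^{-2-\theta})$.

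For $\varphi=u_\vartheta$ the integral in \eqref{proj} is therefore $-\partial_\vartheta\mathcal U+O(r^{-1-\theta})$. Here $\partial_\vartheta\mathcal U$ is the logarithmic potential of $\partial_\vartheta\mu$, which has mean zero on circles. Suppose $A=O(r^{-p})$ with $0\le p\le1$, as we know for $p=0$. By \eqref{jac} and \eqref{mu}, $\partial_\vartheta\mu=O(r^{-2-p-\theta})$. Hence $\partial_\vartheta\mathcal U=O(r^{-p-\theta})$ if $p+\theta<1$. If $p+\theta>1$, it is a linear function of $x$ divided by $r^2$, plus a term decaying at a faster power. After finitely many steps,
\[
u_\vartheta=r^{-2}(\mathbf d\cdot x)u_z+O(r^{-1-\theta})\qquad\text{for }z\ge0,
\]
with $\mathbf d\in\R^2$. Moving the axis of rotation adds an arbitrary horizontal derivative of $u$ to $u_\vartheta$. By \eqref{grad} we can choose the axis so that $\mathbf d=0$. \ \rule{0.5em}{0.5em}

\section{Analysis of Scherk type solutions}\label{scherk}

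Now $\cC=\Pi_+\cup\Pi_-$, where $\Pi_\pm$ has normal $n_\pm=(\mp\sin\vartheta,0,\cos\vartheta)$ for a fixed $\vartheta\in(0,\pi/2)$. Write $y=x_2$, and let $\varrho$ be the distance to the $y$-axis. Near $\Pi_\pm$ we use the coordinates
\[
X=s(\cos\vartheta,0,\pm\sin\vartheta)+ye_2+tn_\pm .
\]

\begin{proposition}\label{scherkprop}
After a translation, $\dist(X,\cC)\le C_b(1+\varrho)^b$ on $Z$ for every $b>0$. For large $\varrho$, $Z$ consists of four graphs as in Lemma \ref{sheet}. The reflections $z\mapsto-z$ and $x_1\mapsto-x_1$ permute them, up to errors that tend to zero as $\varrho\to\infty$, uniformly in $y$.
\end{proposition}

\subsection{Two consequences of the balancing formula}

Fix $b>0$, a large $\Lambda$ and a small $\epsilon_0$. Let $r$ be large, let $r^b\le h\le\epsilon_0r$, and suppose that $Z\cap B_{10r}(q)$ is within $h$ of $q+\cC$. Center the coordinates at $q$. For $|s|\ge\Lambda h$, define $E$, $g$ and $F_\pm=\sigma^{-1}E_t$ on $\Pi_\pm$ by integrating over $|t|\le2h$. We say that $u$ is \emph{$h$-close at $(q,r)$} if in addition each half-plane carries one layer, that is, $|\phi_r*E-\sigma|\le\sigma/4$ at $(s,y)=(\pm3r,0)$.

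In this case \eqref{cacc} gives $\int_Dg\le Ch^2$ for discs $D$ that stay away from the axis by a multiple of their radius. Since $\nabla E=\dv N$, the averages of $E$ on such discs of radius at least $\Lambda h$ stay close to $\sigma$. By Lemma \ref{integer}(ii), $\int_D|E-\sigma|\le Ch^2$. Thus
\begin{equation}\label{strip}
\int_{r'\le|s|\le2r',\ |y|\le4r}(g+|E-\sigma|)\le Ch^2r/r',\qquad\Lambda h\le r'\le2r .
\end{equation}
In particular the one-layer condition is inherited by smaller scales. We also obtain the following fact.
\begin{itemize}
\item[$(*)$] Every point of the axis in $B_{2r}(q)$ has $\Theta(\cdot,Ch)\ge3/2$. Every point of $B_{2r}(q)$ with this property is within $C'h$ of the axis.
\end{itemize}

Let $\chi$ be a standard even cutoff, and define the \emph{tension}
\[
\tau(q,r)=r^{-1}\int\chi(\varrho/r)\chi(y/r)(P+2u_y^2).
\]
Let $\beta(x_1,z)$ be a cutoff that vanishes for $\varrho\le2\Lambda h$, equals $1$ for $\varrho\ge4\Lambda h$, and is a fixed function of $|s|$ on the slabs $|t|\le2h$. Let $T_\cC$ be $\sigma$ times the tangential projection on $\cC$, regarded as a measure.

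\begin{lemma}\label{two}
Let $u$ be $h$-close at $(q,r)$, and put $\varepsilon=h^2r^{-1}\log(r/h)$.

(i) $|\tau(q,r)-\tau(q,r/2)|\le C\varepsilon$.

(ii) Let $Y$ be supported in $B_r(q)$ with $|\nabla^nY|\le Cr^{-n}$ for $n\le3$, and let $\cS$ be the symmetric part of $\nabla Y$. Then
\begin{multline*}
\sigma\sum_\pm\int_{\Pi_\pm}\beta F_\pm\Delta(Y\cdot n_\pm)=\int(1-\beta)(T-T_\cC):\cS\\
-2\sigma\sum_\pm\int_{\Pi_\pm}\beta_sF_\pm\cS_{st}+O(h/\Lambda+\varepsilon).
\end{multline*}
If $\cS=0$ on the axis, the left side is $O(\varepsilon)$.
\end{lemma}

\begin{proof}
(i) Let $\zeta(y)$ be the compactly supported primitive of $r^{-1}\chi(y/r)-2r^{-1}\chi(2y/r)$. Put $\Psi=\varrho\chi(\varrho/r)\zeta(y)$ and $Y=\Psi_y\partial_\varrho-\Psi_\varrho\partial_y$. Then
\[
T:\nabla Y=\Psi_{y\varrho}(u_y^2-u_\varrho^2)+\varrho^{-1}\Psi_y(P+u_y^2+u_\varrho^2)-(\Psi_{yy}-\Psi_{\varrho\varrho})u_\varrho u_y .
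\]
This differs from the integrand of $\tau(q,r)-\tau(q,r/2)$ by at most $C\varrho r^{-2}(P+u_y^2+u_\varrho^2)$. On the slabs, $u_\varrho^2\le2u_s^2+C(h/\varrho)^2u_t^2$. The tube $\varrho\le4\Lambda h$ has energy $O(hr)$. Now use \eqref{strip}.

(ii) We have $\int T:\cS=\int T_\cC:\cS=0$. On each slab, expand $\cS$ to first order in $t$ and use \eqref{id} with $m=t$. With $\tr'$ the tangential trace, the integral of $\beta T:\cS$ becomes
\[
\sigma\int\beta\big(\tr'\cS+F\,\partial_t\tr'\cS+2\nabla F\cdot\cS_{\cdot t}\big).
\]
By \eqref{strip}, the error from the strip $|s|\sim r'$ is at most $C(h^2r/r')\sup|\cS|+Ch^2/r$. Integrate by parts, using $\partial_t\tr'\cS-2\dv\cS_{\cdot t}=-\Delta(Y\cdot n_\pm)$, and sum over dyadic $r'$. If $\cS=0$ on the axis, then $|\cS|\le C\varrho/r^2$, and all terms on the right are $O(\varepsilon)$.
\end{proof}

\subsection{The necks are bounded}

Let $\rho(y)\ge1$ be the least power of $2$ such that some point $q(y)$ of the plane $\{x_2=y\}$ has $\Theta(q(y),\rho(y))\ge3/2$. For $r\ge\rho(y)$ put
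\[
\fh(y,r)=\rho(y)+\sup_{Z\cap B_r(q(y))}\dist(\cdot,q(y)+\cC).
\]

\begin{lemma}\label{holder}
For every small $b>0$ we have $\fh(y,r)\le C_br^b$ for all $y$ and all $r\ge\rho(y)$.
\end{lemma}

\begin{proof}
\textit{Step 1. A Liouville property.} Let $h_j/r_j\to0$. Suppose that, for some $b_0<1$ and every $L\ge1$, $u$ is $CL^{b_0}h_j$-close at $(q_j,Lr_j)$ for large $j$. Suppose also that
\begin{equation}\label{H}
\fh(y,r)\le C_Lh_j(r/r_j)^b\qquad\text{for }|y-y(q_j)|\le Lr_j,\quad\rho(y)\le r\le r_j .
\end{equation}
We claim that, along a subsequence, there are translates of $\cC$ with the following property: in each $B_{Lr_j}(q_j)$, the set $Z$ is within $o(h_j)$ of the translate, and the points $q(y)$ are within $o(h_j)$ of its axis.

In the two applications below, $u$ is also close at all larger scales. So $(*)$ and downward induction on the scale show that $\rho(y)\le Ch_j$ and that $q(y)$ is within $Ch_j$ of the axis through $q_j$. By \eqref{H}, every limit at $(q(y),h_j)$ is $\cC$. The two integrals on the right in Lemma \ref{two}(ii) vanish on each cross-section of an exact translate of $\cC$ when $\cS$ is constant. They are therefore $o(h_j)$. Let $j\to\infty$ and then $\Lambda\to\infty$, and take $Y$ parallel to one of the two planes. We find that the weak limits of $F_\pm(r_j\,\cdot)/h_j$ are harmonic on the whole of $\Pi_\pm$. They grow sublinearly, so they are constant.

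Away from the axis, the heights of $Z$ converge uniformly to these constants, as in Step 1 of Proposition \ref{lin}. Within $\theta r_j$ of the axis, \eqref{H} puts $Z$ within $C\theta^bh_j$ of $q(y)+\cC$. Letting $\theta\to0$ proves the claim.

\textit{Step 2. A H\"older estimate.} Let $h(R)=1+\sup_{Z\cap B_R}\dist(\cdot,\cC)$, and suppose $h\le CR^{b_0}$ with $b_0<1$. Choose $0<b\le b_1\le b_0$ with $b<1/2$ and $b_1-b>2b_0-1$, and form $\bar h$ as in \eqref{major}. We claim that
\[
\mathfrak m(y)=\sup_{r\ge\rho(y)}\frac{\fh(y,r)}{\bar h(r+|y|)}\Big(\frac{r+|y|}r\Big)^b
\]
is bounded. By $(*)$, $\fh(y,r)\le C\bar h(r+|y|)$, so $\mathfrak m$ grows at most polynomially. If it is unbounded, we can therefore find $y_j$ with $\mathfrak m(y_j)\to\infty$ and $\mathfrak m\le C\mathfrak m(y_j)$ for $|y|\le4|y_j|$. Let $r_j$ attain half of the supremum, and put $R_j=|y_j|$ and $h_j=\fh(y_j,r_j)\le2r_j$. Then $r_j=o(R_j)$,
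\begin{equation}\label{large}
h_j\ge c\,\mathfrak m(y_j)R_j^{b_1-b}r_j^b,
\end{equation}
and $\fh(y,r)\le Ch_j(r/r_j)^b$ for $|y-y_j|\le R_j/2$ and $\rho(y)\le r\le R_j$.

If $h_j/r_j\to0$, then \eqref{H} gives $\rho(y_j)=o(h_j)$, and Step 1 gives $\fh(y_j,r_j)=o(h_j)$, which is absurd. So we may assume $h_j\ge cr_j$. The limit at $(q(y_j),r_j)$ then has tangent cone $\cC$ at infinity. It is not a translate of $\cC$: otherwise $\rho(y_j)=o(r_j)$, the point $q(y_j)$ would tend to its axis, and $h_j=o(r_j)$. By Lemma \ref{cones} it is a smooth embedded minimal surface. It is connected, since two components would be crossing planes. By Bi's theorem \cite{Bi}, it is a singly periodic Scherk surface.

Periodicity gives $\tau(q(y_j),Lr_j)\ge cr_j$ for large $j$, with $c$ independent of the large number $L$. By Lemma \ref{two}(i), the tension changes by at most $CL^{2b-1}(\log L)r_j$ between the scales $Lr_j$ and $R_j/20$. Fixing $L$ large, we get $r_j\le C\tau(0,CR_j)$. The same lemma, centered at the origin, gives
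\[
\tau(0,R)\le C+CR^{2b_0-1}\log^2R .
\]
Since $h_j\le2r_j$ and $b_1-b>2b_0-1$, this contradicts \eqref{large}.

\textit{Step 3. Iteration.} By Step 2, Step 1 applies with $q_j=0$, any $r_j\to\infty$ and $h_j=\bar h(r_j)$. This verifies the hypothesis of \eqref{improve}. So the exponent $b_0$ can be replaced by any $b_1>\max(2b_0-1,0)$. Starting from Proposition \ref{rate}, we reach every positive exponent. Finally apply Step 2 with $b=b_1=b_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scherkprop}]
By Lemma \ref{holder}, $u$ is $Cr^b$-close at $(q(y),r)$ for all $y$ and all $r\ge r_0$. Given a test function $\varphi(s,y)=\varphi_0(y)+s\varphi_1(y)+O(s^2)$ at scale $r$, consider
\[
Y_0=\frac{\varphi_0e_3-z\varphi_0'e_2}{\cos\vartheta}+\varphi_1(x_1e_3-ze_1).
\]
Its symmetric gradient vanishes on the axis, and $Y_0\cdot n_\pm=\varphi_0+s\varphi_1$ on $\Pi_\pm$. Cut it off at scale $r$ and add a vertical field that vanishes to second order on $\{x_1=0\}$. This gives $Y$ with $Y\cdot n_\pm=\varphi$ on both planes. By Lemma \ref{two}(ii),
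\begin{equation}\label{center}
\int\beta(F_++F_-)\Delta\varphi=O(r^{2b-1}\log r).
\end{equation}

Take $\varphi=\psi_r$. It follows that the numbers
\[
\phi_r*\big(\beta(F_++F_-)\big)(0)+q(y)\cdot(n_++n_-)
\]
converge as $r\to\infty$ through dyadic values, at a rate independent of $y$. The changes of $\beta$ from one scale to the next contribute only $O(r^{2b-1})$. The limit does not depend on $y$, because a fixed change of center has an effect that tends to zero. We make the limit zero by a vertical translation. Since $n_++n_-=2\cos\vartheta\,e_3$, the case $r=r_0$ shows that the $z$-coordinate of $q(y)$ is bounded. Exchanging the roles of $x_1$ and $z$, we do the same for the $x_1$-coordinate. We may now use the centers $(0,y,0)$ throughout. This proves the first assertion, and Lemma \ref{sheet} gives the four graphs.

Fix a point $(s,y)$ with $|s|$ large. Summing \eqref{center} over dyadic $r\ge|s|/4$ shows that the average of $F_++F_-$ at scale $|s|/4$ about this point is $o(1)$. By Lemma \ref{sheet} and interpolation, $g+|E-\sigma|\le C|s|^{-a'}$ there, with $a'>0$ independent of the small number $b$. So in \eqref{dyadic}, the scales between $1$ and $|s|/4$ contribute $O(|s|^{b-a'}\log|s|)$. For $b<a'$ we conclude that the heights $t$ of the two graphs over $(s,y)$ add up to $o(1)$. The reflection $z\mapsto-z$ sends the point $(s,y,t)$ near $\Pi_+$ to the point $(s,y,-t)$ near $\Pi_-$. This proves the assertion for this reflection, and the other one is treated in the same way.
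\end{proof}

\section{Concluding the proofs of Theorems \ref{main} and \ref{main2}}\label{end}

We use Lemma \ref{planes} of the appendix and the notion of critical point defined there.

\medskip
\begin{proof}[Proof of Theorem \ref{main2}]
If $\Theta_\infty=1$, then (i) holds. Otherwise, by Lemma \ref{cones} and Proposition \ref{rate}, we are in the setting of Section \ref{cat} or of Section \ref{scherk}.

We first reflect in horizontal planes. In both settings there are a constant $c_0>0$ and a function $f\to\infty$ such that $u(x,\cdot)-H(c_0(|\cdot|-f(x)))\to0$, together with its derivative in $z$. This holds as $|x|\to\infty$ in the first setting, and as $|x_1|\to\infty$, uniformly in $x_2$, in the second.

Let $\lambda\ge\lambda_0>0$. Such a vertical line contains no $\lambda$-critical point. Indeed, if $2\lambda-z\ge0$, this follows from the monotonicity of $u$ in the upper layer. If $2\lambda-z<0$, it follows from $|2\lambda-z|\le z-2\lambda_0$. On the remaining lines, $u\le0.9$ only for bounded $|z|$. The asymptotics also exclude symmetry about $\{z=\lambda\}$, for $u$ and, in the second setting, for limits of its translates in $x_2$. Lemma \ref{planes}, applied to $\pm z$, shows that $u$ is even in $z$ and $u_z\ge0$ for $z>0$. The strong maximum principle makes the inequality strict. In the second setting the same argument applies to $-u$ and $x_1$, which gives (iii).

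In the first setting it remains to reflect in vertical planes. Let $|z|$ be large and $|t|\le0.9$. By Proposition \ref{catprop} and evenness, $\{u(\cdot,z)=t\}$ is a curve $r=\rho(\vartheta)$, with $u>t$ inside and $u<t$ outside. Moreover $\sup|\rho'|\to0$ as $|z|\to\infty$. Let $x^\lambda$ be the reflection of $x$ in $\{x_1=\lambda\}$, with $\lambda\ge\lambda_0$. If $(x,z)$ is $\lambda$-critical for $-u$, then $x$ lies inside or on such a curve, and $x^\lambda$ lies outside or on it. Hence
\[
|x|-|x^\lambda|\le o(1)\,|x-x^\lambda|/|x| .
\]
But $|x|^2-|x^\lambda|^2=2\lambda|x-x^\lambda|$, so $|x|-|x^\lambda|\ge\lambda_0|x-x^\lambda|/|x|$. Thus critical points have bounded $z$, and then $u\ge-0.9$ bounds $x$. The same curves exclude symmetry about $\{x_1=\lambda\}$. So Lemma \ref{planes} applies to $-u$ in every horizontal direction. Hence $u$ is axially symmetric with $u_r<0$, which is (ii).
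\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $A(R)=R^{-2}\int_{D_R\times\R}e$. By \eqref{decay} and the growth condition, $A(R)\le CR$, and \eqref{cacc} gives $R^{-2}\int_{D_R}g\le o(1)(1+A(2R))$. Lemma \ref{integer}(i) gives $\int e\,dz\le E+g\le2\sigma+Cg$ for large $|x|$. Hence
\[
A(R)\le2\sigma\pi+o(1)+o(1)A(2R).
\]
Iterating outward shows that $A$ is bounded, and then $\limsup A\le2\sigma\pi$. So $\Theta_\infty\le2$. The blow-down is supported in $\{z=0\}$, so we are in case (i) or (ii) of Theorem \ref{main2}, with a vertical axis.
\end{proof}

\section{Appendix}

\subsection{The moving plane argument}

Let $t$ be a Euclidean coordinate, and let $X^\lambda$ be the reflection of $X$ in $\{t=\lambda\}$. Call $X$ \emph{$\lambda$-critical} if $t(X)>\lambda$, $u(X)<u(X^\lambda)$, and the interval $[u(X),u(X^\lambda)]$ meets $[-0.9,0.9]$. Let $\Gamma$ be either $\{0\}$ or a line through the origin in $\{t=0\}$.

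\begin{lemma}\label{planes}
Suppose that for each $\lambda_0>0$, the $\lambda$-critical points with $\lambda\ge\lambda_0$ stay at bounded distance from $\Gamma$. Suppose that no limit of translates of $u$ by vectors of $\Gamma$ is symmetric about a plane $\{t=\lambda\}$ with $\lambda>0$. Then $u(X)\ge u(X^\lambda)$ whenever $t(X)>\lambda\ge0$.
\end{lemma}

\begin{proof}
If there is no $\lambda$-critical point, then $w=(u(X^\lambda)-u(X))_+$ is bounded, vanishes on $\{t=\lambda\}$, and satisfies $\Delta w\ge w$ in $\{t>\lambda\}$. So $w=0$.

Suppose critical points exist for some positive $\lambda$, and let $\lambda_*<\infty$ be the supremum of these values. By continuity, the desired inequality holds at $\lambda_*$. Take $\lambda_j$-critical points $X_j$ with $\lambda_j\to\lambda_*$, translate along $\Gamma$ so that they are bounded, and pass to a limit $\bar u$. The function $\bar u(X)-\bar u(X^{\lambda_*})$ is nonnegative in $\{t>\lambda_*\}$ and solves a linear equation. It has an interior zero, or a vanishing normal derivative on the boundary. By the strong maximum principle and the Hopf lemma it vanishes identically, contrary to the hypothesis.
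\end{proof}

\begin{thebibliography}{99}

\bibitem{ADW} O. Agudelo, M. del Pino, J. Wei. \textit{Solutions with multiple catenoidal ends to the Allen-Cahn equation in $\R^3$}. J. Math. Pures Appl. 103 (2015), 142--218.

\bibitem{Allard} W. K. Allard. \textit{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}. Proc. Sympos. Pure Math. 44 (1986), 1--28.

\bibitem{AA} W. K. Allard, F. J. Almgren. \textit{The structure of stationary one dimensional varifolds with positive density}. Invent. Math. 34 (1976), 83--97.

\bibitem{AC} L. Ambrosio, X. Cabr\'e. \textit{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}. J. Amer. Math. Soc. 13 (2000), 725--739.

\bibitem{BMW} S. Becker-Kahn, P. Minter, N. Wickramasekera. \textit{On the nature of stationary integral varifolds near multiplicity 2 planes}. arXiv:2507.13148.

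\bibitem{Bi} Y. Bi. \textit{Minimal surfaces with density two at infinity}. arXiv:2611.08212.

\bibitem{CGS} L. Caffarelli, N. Garofalo, F. Seg\`ala. \textit{A gradient bound for entire solutions of quasi-linear equations and its consequences}. Comm. Pure Appl. Math. 47 (1994), 1457--1473.

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra. \textit{Stable solutions of the Allen-Cahn equation in dimension three are one-dimensional}. arXiv:2609.30194.

\bibitem{CL} W. Chen, C. Li. \textit{Classification of solutions of some nonlinear elliptic equations}. Duke Math. J. 63 (1991), 615--622.

\bibitem{Delort} J.-M. Delort. \textit{Existence de nappes de tourbillon en dimension deux}. J. Amer. Math. Soc. 4 (1991), 553--586.

\bibitem{DKPW} M. del Pino, M. Kowalczyk, F. Pacard, J. Wei. \textit{Multiple-end solutions to the Allen-Cahn equation in $\R^2$}. J. Funct. Anal. 258 (2010), 458--503.

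\bibitem{DKW11} M. del Pino, M. Kowalczyk, J. Wei. \textit{On De Giorgi's conjecture in dimension $N\ge9$}. Ann. of Math. 174 (2011), 1485--1569.

\bibitem{DKW13} M. del Pino, M. Kowalczyk, J. Wei. \textit{Entire solutions of the Allen-Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$}. J. Differential Geom. 93 (2013), 67--131.

\bibitem{FS} E. Florit-Simon. \textit{Phase transitions with bounded index: parallels to De Giorgi's conjecture}. arXiv:2602.03136.

\bibitem{GG} N. Ghoussoub, C. Gui. \textit{On a conjecture of De Giorgi and some related problems}. Math. Ann. 311 (1998), 481--491.

\bibitem{Gui} C. Gui. \textit{Symmetry of some entire solutions to the Allen-Cahn equation in two dimensions}. J. Differential Equations 252 (2012), 5853--5874.

\bibitem{GLW} C. Gui, Y. Liu, J. Wei. \textit{Two-end solutions to the Allen-Cahn equation in $\R^3$}. arXiv:1502.05963.

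\bibitem{GWW} C. Gui, K. Wang, J. Wei. \textit{Axially symmetric solutions of Allen-Cahn equation with finite Morse index}. arXiv:1901.11263.

\bibitem{Hu} Y. Hu. \textit{Finite Morse index Allen-Cahn solutions in dimension three: nodal ends and energy asymptotics}. arXiv:2612.03210.

\bibitem{HT} J. Hutchinson, Y. Tonegawa. \textit{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}. Calc. Var. Partial Differential Equations 10 (2000), 49--84.

\bibitem{KLP} M. Kowalczyk, Y. Liu, F. Pacard. \textit{The classification of four-end solutions to the Allen-Cahn equation on the plane}. Anal. PDE 6 (2013), 1675--1718.

\bibitem{Stable3} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu. \textit{Stable De Giorgi conjecture of the Allen-Cahn equation in $\R^3$}. arXiv:2609.21680.

\bibitem{LWWW} Y. Liu, K. Wang, J. Wei, K. Wu. \textit{Finite Morse index solutions of the Allen-Cahn equation in $\R^3$}. arXiv:2609.15688.

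\bibitem{MW} W. H. Meeks III, M. Wolf. \textit{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}. J. Amer. Math. Soc. 20 (2007), 441--465.

\bibitem{Modica} L. Modica. \textit{A gradient bound and a Liouville theorem for nonlinear Poisson equations}. Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{OAI} OpenAI. \textit{A positive resolution of De Giorgi's conjecture in dimension eight}. Preprint, 2026.

\bibitem{Savin} O. Savin. \textit{Regularity of flat level sets in phase transitions}. Ann. of Math. 169 (2009), 41--78.

\bibitem{Schoen} R. Schoen. \textit{Uniqueness, symmetry, and embeddedness of minimal surfaces}. J. Differential Geom. 18 (1983), 791--809.

\bibitem{Simon} L. Simon. \textit{Cylindrical tangent cones and the singular set of minimal submanifolds}. J. Differential Geom. 38 (1993), 585--652.

\bibitem{Wang} K. Wang. \textit{A new proof of Savin's theorem on Allen-Cahn equations}. J. Eur. Math. Soc. 19 (2017), 2997--3051.

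\end{thebibliography}
\end{document}
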